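\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{prop}{Proposition}
\newtheorem{thr}[prop]{Theorem}
\newtheorem{coro}[prop]{Corollary}
\newtheorem{lemma}[prop]{Lemma}
\newtheorem{de}[prop]{Definition}
\newtheorem{ques}[prop]{Question}

\newcommand{\om}{\omega}
\newcommand{\baire}{\omega^\omega}
\newcommand{\sub}{\subseteq}
\newcommand{\nab}{\nabla(\omega+1)^\omega}
\newcommand{\bx}{\square(\omega+1)^\omega}
\newcommand{\rest}{{\upharpoonright}}
\newcommand{\Sm}{\mathcal{S}}
\newcommand{\Fil}{\mathcal{F}}
\newcommand{\An}{\mathcal{A}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\ZFC}{\mathsf{ZFC}}
\newcommand{\bb}{\mathfrak{b}}
\newcommand{\dd}{\mathfrak{d}}
\newcommand{\cc}{\mathfrak{c}}

\title{Non-Normality of Countable Box and Nabla Products}
\author{Claude}
\date{Autonomous unpublished manuscript}

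\begin{document}
\maketitle

\begin{abstract}
It is consistent that neither the box product $\bx$ nor the nabla product $\nab$ is normal, and that neither is countably paracompact. Hence normality of each of $\bx$, $\square[0,1]^\om$ and $\square\mathbb{R}^\om$ is independent of $\ZFC$, which settles the box product problem. Roitman's principle $\Delta$ is also independent.

The models are ccc forcing extensions, and no large cardinals are used. In them $\bb<\dd$ can be any two uncountable regular cardinals, and $\cc$ any larger cardinal of uncountable cofinality. This includes the least possible values, $\bb=\om_1$, $\dd=\om_2$ and $\cc=\om_3$.
\end{abstract}

\section{Introduction}

Let $X_n$, for $n\in\om$, be spaces. (Factors are always non-empty and Tychonoff.) Their \emph{box product}, $\square_n X_n$, is the set $\prod_n X_n$ with the topology generated by arbitrary products of open sets. Identifying points which differ in only finitely many coordinates gives the \emph{nabla product}, $\nabla_n X_n$.

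The box product problem, which goes back to Tietze in the 1940s, asks whether $\square\mathbb{R}^\om$ is normal; see \cite{RW,BBD}. Rudin \cite{Rudin} proved that it is paracompact under $\mathsf{CH}$. What remained was to decide whether an extra axiom is needed, either for $\square\mathbb{R}^\om$ or for its closed subspaces $\square[0,1]^\om$ and $\bx$. Kunen \cite{Kunen} reduced paracompactness of $\bx$ to that of $\nab$, and both spaces are paracompact if $\bb=\dd$ (van Douwen \cite{vD80}) or $\dd=\cc$ (Roitman \cite{Roitman}). In the other direction, normality fails in $\ZFC$ if the irrationals are added as one more factor (van Douwen \cite{vD75}), or if there are $\om_1$ factors (Lawrence \cite{Law96}).

Roitman later isolated a combinatorial principle, $\Delta$, which follows from each of $\bb=\dd$, $\dd=\cc$ and her Model Hypothesis. Barriga-Acosta and Gartside \cite{BG} proved that $\Delta$ is equivalent to monotone normality of $\nab$, and that it makes $\bx$ paracompact. Following Roitman, they asked whether $\Delta$ is a theorem of $\ZFC$. Since then Barriga-Acosta, Brian and Dow \cite{BBD} have shown that the Model Hypothesis can fail, and have established $\Delta$ in many new models. They record that no model was known in which $\Delta$ fails, or in which $\bx$ or $\square\mathbb{R}^\om$ is not normal.

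We construct such models. Our main result (Theorem~\ref{T:main}) is that \emph{every model of $\ZFC$ has a ccc extension in which $\bx$ and $\nab$ are neither normal nor countably paracompact}. So the box product problem and $\Delta$ are both independent of $\ZFC$ (Corollary~\ref{C:indep}). In the extension a box product of metrizable spaces is normal only when all but finitely many factors are discrete (Corollary~\ref{C:metric}). By the theorems of van Douwen and Roitman, any such model satisfies $\bb<\dd<\cc$. When $\dd$ is regular there is no further restriction on these three cardinals (Corollary~\ref{C:values}). We leave open the case of singular $\dd$.

The proof has two parts. In Section~\ref{S:test} we attach to a directed set $\Lambda$ a test space, whose points are the non-cofinal subsets of $\Lambda$. We show in $\ZFC$ that it is not normal when $\Lambda$ is the product of two distinct uncountable regular cardinals. In Section~\ref{S:embed} we give a combinatorial condition under which the test space is a closed subspace of $\nab$, and derive the main results. The forcing which makes that condition true is built in Section~\ref{S:forcing}. Some questions are collected at the end.

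Several ingredients have earlier sources. The treatment of $\nab$ through partial functions is Roitman's, and test spaces are used in \cite{BG} to refute hereditary normality of other nabla products. Like Hechler's forcing \cite{Hechler}, ours gives $(\baire,\le^*)$ a prescribed cofinal type. It is a variant of Laver forcing with a filter (see \cite{Groszek}), and we analyze it with a rank function of the kind introduced by Baumgartner and Dordal \cite{BD}. The nested filters on words were suggested by the use of idempotent ultrafilters in Ramsey theory, as in \cite{Gowers}, although no ultrafilters appear below.

\section{Preliminaries}

\subsection{Set Theory}

As usual, $\bb$ and $\dd$ are the least sizes of an unbounded and of a dominating family in $(\baire,\le^*)$. The ground model is $V$, and stronger forcing conditions are smaller.

A \emph{label poset} is a non-empty well-founded partial order $\Lambda$ in which every countable set has a strict upper bound. Its elements are \emph{labels}. For $a\sub\Lambda$ and $\mu\in\Lambda$ write $a\ge\mu$ if $\nu\ge\mu$ for every $\nu\in a$. In particular $\emptyset\ge\mu$. Call $a$ \emph{small} if it is not cofinal, in other words if for some $\mu$ no element of $a$ is $\ge\mu$. The small sets form an ideal containing the singletons.

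\begin{lemma}\label{L:cover}
Let $\Lambda$ be a label poset and $Y$ a set, both in $V$. If $F:Y\to\Lambda$ lies in a ccc extension of $V$, then there is $F':Y\to\Lambda$ in $V$ with $F(y)\le F'(y)$ for all $y$.
\end{lemma}
\begin{proof}
A name for $F(y)$ has countably many possible values. Let $F'(y)$ bound them.
\end{proof}

\subsection{Box and Nabla Products}

We regard $x\in(\om+1)^\om$ as the partial function $\{(m,x(m)):x(m)<\om\}$. Differences such as $x\setminus y$ are differences of graphs. Write $x\sub^* y$ if $x\setminus y$ is finite, and $x=^*y$ if also $y\sub^*x$. For $h\in\baire$, write $x>^*h$ if $x(m)>h(m)$ for all but finitely many $m$ in the domain of $x$. Thus $x$ is finite if and only if $x>^*h$ for every $h$.

Let $\pi:\bx\to\nab$ be the quotient map, and $\overline{x}=\pi(x)$. The map $\pi$ is open, and the sets
\[ N(x,h)=\{\overline{y}: x\sub^* y \text{ and } y\setminus x>^*h\},\qquad h\in\baire, \]
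form a base of open neighborhoods at $\overline{x}$. We include a proof of the following case of a lemma of Kunen.

\begin{lemma}[Kunen \cite{Kunen}]\label{L:closedmap}
The map $\pi$ is closed.
\end{lemma}
\begin{proof}
Let $O$ be open and contain $\pi^{-1}(\overline{x})$. We need $h$ with $\pi^{-1}N(x,h)\sub O$. Let $B_m(h)$ be $\{x(m)\}$ if $x(m)<\om$, and $(h(m),\om]$ otherwise. For each $n$ the tube lemma gives $h_n$ such that $(\om+1)^n\times\prod_{m\ge n}B_m(h_n)\sub O$. Take $h(m)=\max_{n\le m}h_n(m)$.
\end{proof}

Two partial functions \emph{switch} if they agree almost everywhere on their common domain, and both of their differences are infinite. Roitman's $\Delta$ says that one can assign $F(x)\in\baire$ to each $x$ with infinite, co-infinite domain so that no switching pair has both $x\setminus y>^*F(y)$ and $y\setminus x>^*F(x)$. All we need about it is the theorem from \cite{BG} that $\Delta$ holds if and only if $\nab$ is monotonically normal.

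\subsection{Obstructions to Normality}

\begin{de}
An \emph{obstruction} in a space $X$ consists of pairwise disjoint sets $Z,Y_0,Y_1,\dots$, whose union is closed and discrete, such that $Z\cap\bigcap_n\overline{O_n}\ne\emptyset$ whenever each $O_n$ is an open set containing $Y_n$.
\end{de}

An obstruction in a closed subspace of $X$ is clearly an obstruction in $X$.

\begin{lemma}\label{L:obstruction}
(1) A space with an obstruction is not normal, not countably paracompact, and not collectionwise Hausdorff.

(2) If $\nab$ has an obstruction, then $\bx$ is neither normal nor countably paracompact.
\end{lemma}
\begin{proof}
(1) The closed sets $Z$ and $\bigcup_nY_n$ do not have disjoint neighborhoods. So the space $X$ is neither normal nor collectionwise Hausdorff. The sets $G_n=X\setminus\bigcup_{k\ne n}Y_k$ form an open cover. If $X$ were countably paracompact, there would be a locally finite open cover $(O_n)_n$ with $O_n\sub G_n$. Then $Y_n\sub O_n$, and a point of $\bigcap_n\overline{O_n}$ contradicts local finiteness.

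(2) Suppose $O_n$ is open and contains $\pi^{-1}Y_n$. By Lemma~\ref{L:closedmap} there are open $O_n'\supseteq Y_n$ with $\pi^{-1}O_n'\sub O_n$. Take $\overline{z}\in Z\cap\bigcap_n\overline{O_n'}$. Since $\pi$ is open, $z\in\pi^{-1}Z\cap\bigcap_n\overline{O_n}$. Also $\pi^{-1}Z$, and every union of sets $\pi^{-1}Y_n$, is closed. These are the only facts used in (1) to refute normality and countable paracompactness.
\end{proof}

\section{A Non-Normal Test Space}\label{S:test}

Let $\Lambda$ be a label poset, and let $\Sm=\Sm(\Lambda)$ be the family of its small subsets. For $a\in\Sm$ and $\mu\in\Lambda$ set
\[ U(a,\mu)=\{b\in\Sm: a\sub b\text{ and } b\setminus a\ge\mu\}. \]
If $b\in U(a,\mu)$ then $U(b,\mu)\sub U(a,\mu)$. As $\Lambda$ is directed, there is a topology on $\Sm$ in which the sets $U(a,\mu)$ form a base of open neighborhoods at $a$. \emph{In a forcing extension, $\Sm$ always means the family computed in $V$, with the topology generated by the same base.}

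\begin{prop}\label{P:test}
Let $\kappa<\lambda$ be uncountable regular cardinals, and order $\Lambda=\kappa\times\lambda$ coordinatewise. Then $\Sm(\Lambda)$ has an obstruction, in $V$ and in every ccc extension of $V$.
\end{prop}

We first describe the obstruction, working in $V$. The label $(j,\xi)$ has \emph{row} $j$ and \emph{column} $\xi$. For $t\sub\Lambda$ let $\rho(t)$ be the supremum of its rows and $\delta(t)$ the supremum of its columns, where $\sup\emptyset=0$. So $t$ is bounded when $\rho(t)<\kappa$ and $\delta(t)<\lambda$. Fix $\gamma:\lambda\to\kappa$ which takes each value on an unbounded set, and for bounded $t$ put
\[ \beta(t)=\max\{\rho(t),\gamma(\delta(t))\}. \]

\begin{de}
A \emph{path} is a chain $t\sub\Lambda$, with at most one point in each column, such that $j\le\beta(t\cap(\kappa\times\xi))$ whenever $(j,\xi)\in t$. A \emph{successor} of a bounded path $t$ is a label $(j,\xi)$ with $\rho(t)\le j\le\beta(t)$ and $\xi>\delta(t)$.
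\end{de}

Adding a successor to a bounded path gives a bounded path which end-extends it. The union of a sequence of paths, each end-extending the earlier ones, is a path. The bound $\beta$ will make the set of paths discrete, while $\gamma$ lets us raise that bound without leaving the current row.

Let $Y$ be the set of paths $y$ with $\delta(y)=\lambda$, and $Z$ the set of paths $z$ with $\rho(z)=\kappa$. If $y\in Y$, then some row $j$ contains $\lambda$ many points of $y$, and as $y$ is a chain, $\rho(y)=j<\kappa$. Hence $Y\cap Z=\emptyset$, and every path is small. Partition $\kappa$ into unbounded sets $R_n$, for $n\in\om$, and put $Y_n=\{y\in Y:\rho(y)\in R_n\}$.

\begin{lemma}\label{L:discrete}
Every $a\in\Sm$ has a basic neighborhood containing no path other than, possibly, $a$.
\end{lemma}
\begin{proof}
Take $\mu_0$ such that no element of $a$ is $\ge\mu_0$. If $t\neq a$ is a path in $U(a,\mu_0)$, then $a=\{\nu\in t:\nu\not\ge\mu_0\}$ is a proper initial segment of $t$. So $a$ is bounded, and the first point of $t\setminus a$ has row at most $\beta(a)$. Thus either $U(a,\mu_0)$ is as required, or $a$ is bounded and we can use $U(a,\mu)$ for any $\mu\ge\mu_0$ whose row exceeds $\beta(a)$.
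\end{proof}

The next lemma is a Baire category argument inside a single row.

\begin{lemma}\label{L:inner}
Let $F:Y\to\Lambda$, let $s$ be a bounded path, and let $\rho(s)\le j<\kappa$. Then there are a bounded path $t$ end-extending $s$, with $\rho(t)=j$, and a successor $g$ of $t$, such that:
\begin{itemize}
\item[$(*)$] for every $\xi<\lambda$ there is $y\in Y$ with $t\sub y$, $\rho(y)=j$, $y\setminus t\ge(j,\xi)$ and $F(y)\le g$.
\end{itemize}
\end{lemma}
\begin{proof}
Suppose not. List $\Lambda$ as $\{(j_\alpha,\xi_\alpha):\alpha<\lambda\}$. We build an end-extending sequence of bounded paths $s_\alpha$, for $\alpha<\lambda$, with $\rho(s_\alpha)=j$. To start, pick $\eta>\delta(s)$ with $\gamma(\eta)=j$, and let $s_0=s\cup\{(\rho(s),\eta),(j,\eta+1)\}$. At limits take unions, which are bounded because $\lambda$ is regular.

Given $s_\alpha$, pick $\eta>\max\{\delta(s_\alpha),\xi_\alpha\}$ with $\gamma(\eta)=\max\{j,j_\alpha\}$. Put
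\[ t_\alpha=s_\alpha\cup\{(j,\eta)\}\quad\text{and}\quad g_\alpha=(\gamma(\eta),\eta+1). \]
Then $g_\alpha$ is a successor of $t_\alpha$, and $g_\alpha\ge(j_\alpha,\xi_\alpha)$. By assumption $(*)$ fails for $t_\alpha$ and $g_\alpha$ at some column $\zeta_\alpha$. It then fails at all larger columns, so we may take $\zeta_\alpha>\eta$. Let $s_{\alpha+1}=t_\alpha\cup\{(j,\zeta_\alpha)\}$.

Now $y=\bigcup_\alpha s_\alpha$ is in $Y$, and $\rho(y)=j$. Take $\alpha$ with $F(y)=(j_\alpha,\xi_\alpha)$. Then $t_\alpha\sub y$, $y\setminus t_\alpha\ge(j,\zeta_\alpha)$ and $F(y)\le g_\alpha$, contrary to the choice of $\zeta_\alpha$.
\end{proof}

\begin{lemma}\label{L:outer}
For every $F:Y\to\Lambda$ there is $z\in Z$ such that, for all $n\in\om$ and $\mu\in\Lambda$, some $y\in Y_n$ has $y\setminus z\ge\mu$ and $z\setminus y\ge F(y)$.
\end{lemma}
\begin{proof}
We build an end-extending sequence of bounded paths $s_i$, for $i<\kappa$. Let $s_0=\emptyset$. At limits take unions, which are bounded by regularity of $\kappa$ and $\lambda$. Given $s_i$, where $i\in R_n$, choose $j_i\in R_n$ with $j_i\ge\max\{i,\rho(s_i)\}$. Apply Lemma~\ref{L:inner} to $s_i$ and $j_i$ to get $t_i$ and $g_i$, and let $s_{i+1}=t_i\cup\{g_i\}$. Then $z=\bigcup_i s_i$ is in $Z$, and $z\setminus t_i\ge g_i$ for every $i$.

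Given $n$ and $\mu=(j,\xi)$, take $i\in R_n$ with $i\ge j$. Let $y$ be given by $(*)$ for $t_i$, $g_i$ and $\xi$. Then $y\in Y_n$. As $t_i\sub y\cap z$, we have $y\setminus z\ge(j_i,\xi)\ge\mu$ and $z\setminus y\ge g_i\ge F(y)$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{P:test}]
Work in $V$ or in a ccc extension, with the sets $Z$ and $Y_n$ defined in $V$. By Lemma~\ref{L:discrete} their union is closed and discrete. Let $O_n\supseteq Y_n$ be open, and choose $F:Y\to\Lambda$ with $U(y,F(y))\sub O_n$ for $y\in Y_n$. By Lemma~\ref{L:cover} we may suppose $F\in V$. Apply Lemma~\ref{L:outer} in $V$ to get $z$. For any $n$ and $\mu$, the corresponding $y\in Y_n$ satisfies
\[ y\cup z\in U(z,\mu)\cap U(y,F(y))\sub U(z,\mu)\cap O_n. \]
Hence $z\in\bigcap_n\overline{O_n}$.
\end{proof}

\section{Closed Embeddings into \texorpdfstring{$\nab$}{Nabla}}\label{S:embed}

\subsection{Realizations}

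Let $\Lambda$ be any label poset in $V$, and $\Sm=\Sm(\Lambda)$.

\begin{de}
A \emph{realization} of $\Sm$ is a family $(x_a)_{a\in\Sm}$ in $(\om+1)^\om$ such that:
\begin{itemize}
\item[(R1)] for each $h\in\baire$ there is $\varphi(h)\in\Lambda$ such that, for all $a,b\in\Sm$, if $a\setminus b\ge\varphi(h)$ then $x_a\setminus x_b>^*h$;
\item[(R2)] for each $\mu\in\Lambda$ there is $h_\mu\in\baire$ such that, for all $a,b\in\Sm$, if $x_a\setminus x_b>^*h_\mu$ then $a\setminus b\ge\mu$.
\end{itemize}
\end{de}

Here is our main technical result. It is proved in Section~\ref{S:forcing}.

\begin{thr}\label{T:forcing}
For every label poset $\Lambda$ there is a ccc forcing, of size at most $2^{|\Lambda|}$, such that in the extension $\Sm(\Lambda)$ has a realization.
\end{thr}

The next two lemmas are read in any ccc extension of $V$.

\begin{lemma}\label{L:embedding}
If $(x_a)_{a\in\Sm}$ is a realization, then $f(a)=\overline{x_a}$ defines a homeomorphism of $\Sm$ onto a closed subspace of $\nab$.
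\end{lemma}
\begin{proof}
If $a\sub b$, then (R1) gives $x_a\setminus x_b>^*h$ for all $h$, so $x_a\sub^*x_b$. Hence $f$ maps $U(a,\varphi(h))$ into $N(x_a,h)$, and is continuous. If $x_a=^*x_b$, then by (R2) both $a\setminus b$ and $b\setminus a$ are $\ge\mu$ for every $\mu$, and so are empty. Thus $f$ is injective.

To see that $f$ is closed, let $B\sub\Sm$ and let $\overline{x}$ be in the closure of $f[B]$. We find $a\in\overline{B}$ with $f(a)=\overline{x}$. Extend the partial function $x$ to some $h\in\baire$, and put $\mu=\varphi(h)$. Let $B'=\{b\in B:f(b)\in N(x,h_\mu)\}$. Then $\overline{x}$ is in the closure of $f[B']$.

For $b,b'\in B'$ we have $x_b\setminus x_{b'}\sub^*x_b\setminus x>^*h_\mu$, so $b\setminus b'\ge\mu$. Therefore the set $a=\{\nu\in b:\nu\not\ge\mu\}$, which is in $\Sm$, is the same for all $b\in B'$. For any such $b$, (R1) gives $x\setminus x_a\sub^*x_b\setminus x_a>^*h$. Since $h$ extends $x$, it follows that $x\sub^*x_a$.

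Now take any $g\in\baire$, and pick $b\in B'$ with $f(b)\in N(x,g)$. From $x\sub^*x_a\sub^*x_b$ we get
\[ x_a\setminus x>^*g\quad\text{and}\quad x_b\setminus x_a>^*g. \]
As $g$ is arbitrary, the first relation shows $x=^*x_a$. The second, with $g=h_\nu$, shows that $B$ meets $U(a,\nu)$ for every $\nu$.
\end{proof}

\begin{lemma}\label{L:cardinals}
If $\kappa<\lambda$ are uncountable regular cardinals and $\Sm(\kappa\times\lambda)$ has a realization, then $\bb=\kappa$ and $\dd=\lambda$.
\end{lemma}
\begin{proof}
Let $y_\mu=x_{\{\mu\}}\setminus x_\emptyset$. This is infinite, by (R2) applied to a label strictly above $\mu$. Let $g_\mu(m)$ be the value of $y_\mu$ at the first point of its domain which is $\ge m$. If $h$ is non-decreasing and $\mu\ge\varphi(h)$, then $y_\mu>^*h$, and so $h\le^*g_\mu$. Hence $\dd\le\lambda$. Since every set of fewer than $\kappa$ labels is bounded, also $\bb\ge\kappa$.

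If $h_\nu\le^*h$ then $y_{\varphi(h)}>^*h_\nu$, and so $\varphi(h)\ge\nu$. Hence $\varphi$ takes dominating families to cofinal sets, and $\{h_{(j,0)}:j<\kappa\}$ is unbounded. So $\dd\ge\lambda$ and $\bb\le\kappa$.
\end{proof}

\subsection{Not Normal}

\begin{thr}\label{T:main}
Let $\kappa<\lambda$ be uncountable regular cardinals, and let $\theta=\theta^{\aleph_0}\ge2^\lambda$. There is a ccc forcing extension in which $\bb=\kappa$, $\dd=\lambda$, $\cc=\theta$, and:

(1) $\bx$ is neither normal nor countably paracompact;

(2) $\nab$ is not normal, not countably paracompact, and not collectionwise Hausdorff;

(3) $\Delta$ fails.
\end{thr}
\begin{proof}
Force as in Theorem~\ref{T:forcing} with $\Lambda=\kappa\times\lambda$. This forcing is ccc and has size at most $\theta$, so $\theta^{\aleph_0}=\theta$ remains true. Now add $\theta$ random reals with the measure algebra. This second step, whose only purpose is to make $\cc=\theta$, is ccc and $\baire$-bounding (see \cite{BJ}). The realization survives: (R2) is absolute, and (R1) is preserved because each new element of $\baire$ lies below an old one.

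In the final model, Lemma~\ref{L:cardinals} gives the values of $\bb$ and $\dd$. By Proposition~\ref{P:test} and Lemma~\ref{L:embedding}, $\nab$ has an obstruction. So (1) and (2) follow from Lemma~\ref{L:obstruction}. Since $\Delta$ implies that $\nab$ is monotonically normal \cite{BG}, (3) follows from (2).
\end{proof}

Under $\mathsf{CH}$ the space $\square\mathbb{R}^\om$ is paracompact \cite{Rudin}, as is $\nab$ \cite{Kunen}, and $\Delta$ holds (see \cite{BG}). Since $\bx$ embeds as a closed subspace of $\square[0,1]^\om$, which is closed in $\square\mathbb{R}^\om$, we obtain:

\begin{coro}\label{C:indep}
Let $X$ be any of $\bx$, $\nab$, $\square[0,1]^\om$ and $\square\mathbb{R}^\om$. If $\ZFC$ is consistent, then each of the statements `$X$ is normal', `$X$ is paracompact' and `$X$ is countably paracompact' is independent of $\ZFC$. So is $\Delta$.
\end{coro}

Under $\mathsf{GCH}$, every cardinal $\theta>\lambda$ of uncountable cofinality satisfies the hypothesis of Theorem~\ref{T:main}. Hence:

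\begin{coro}\label{C:values}
Assume $\mathsf{GCH}$. Let $\kappa<\lambda<\theta$ be cardinals of uncountable cofinality, with $\kappa$ and $\lambda$ regular. In some ccc extension $(\bb,\dd,\cc)=(\kappa,\lambda,\theta)$ and $\bx$ is not normal.
\end{coro}

\begin{coro}\label{C:metric}
In the models of Theorem~\ref{T:main} the following hold.

(1) If infinitely many factors of a box product, or of a countable nabla product, contain a non-trivial convergent sequence, then the product is neither normal nor countably paracompact.

(2) A box product of metrizable spaces is normal if and only if all but finitely many factors are discrete.
\end{coro}
\begin{proof}
For (1), choose a copy of $\om+1$ in each of countably infinitely many factors, and a point in each remaining factor. This gives a closed copy of $\bx$, respectively $\nab$. One direction of (2) follows. For the other, the box product is then a finite product of metrizable spaces and one discrete space.
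\end{proof}

For example, $\square\mathbb{Q}^\om$, which is consistently paracompact \cite{Law88}, is consistently not normal. Also, let $A(\om_1)$ be the one-point compactification of the discrete space of size $\om_1$. It is asked in \cite{BG} whether $\bb=\om_1$ is enough to make $\nabla A(\om_1)^\om$ monotonically normal. Taking $\kappa=\om_1$ shows that it is not even enough for normality.

\section{Forcing a Realization}\label{S:forcing}

This section proves Theorem~\ref{T:forcing}. Fix a label poset $\Lambda$, and let $\Sm=\Sm(\Lambda)$.

The sequences $x_a$ are written from left to right. A move of type $\nu$ writes a number $k$, at the next place $m$, in those $x_a$ with $\nu\in a$. It then carries out finitely many moves of lower type. The point is that $k$ may be chosen \emph{after} those lower moves. Given a name $\dot h$, for all sufficiently high $\nu$ the lower moves can settle $\dot h(m)$ without reference to $k$, and then $k$ can be taken above $\dot h(m)$.

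\subsection{Positions and Moves}

A \emph{position} $s$ consists of a length $n_s\in\om$, a finite support $u_s\sub\Sm$, and a sequence $s_a\in(\om+1)^{n_s}$ for each $a\in u_s$. Write $s\sqsubseteq t$ if $n_s\le n_t$, $u_s\sub u_t$, and $t_a$ extends $s_a$ for all $a\in u_s$.

For $J\sub\Sm$, the position $s\rest J$ has length $n_s$ and keeps just the sequences $s_a$ with $a\in u_s\cap J$. If $J$ is countable, there are only countably many positions of the form $s\rest J$. A set of positions is \emph{$J$-determined} if membership of $s$ in it depends only on $s\rest J$.

The \emph{free moves} are the \emph{pause}, $\circ$, and the pairs $(a,\sigma)$ with $a\in\Sm$ and $\sigma\in(\om+1)^{<\om}$. By recursion on $\nu\in\Lambda$, a \emph{$\nu$-word} is a finite sequence of moves, each either free or of some type $\nu'<\nu$, and a \emph{move of type $\nu$} is a triple $(\nu,w,k)$, where $w$ is a $\nu$-word and $k\in\om$. Let $M_\nu$ be the set of moves of type $\nu$.

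Moves act on positions as follows. A word acts by applying its moves in order.
\begin{itemize}
\item $s\cdot\circ$ has length $n_s+1$, and is obtained by appending $\om$ to every $s_a$.
\item If $a\notin u_s$ and $\sigma$ has length $n_s$, then $s\cdot(a,\sigma)$ is obtained by adding $a$ to the support, with sequence $\sigma$. Otherwise $s\cdot(a,\sigma)=s$.
\item $s\cdot(\nu,w,k)=s^{\nu,k}\cdot w$. Here $s^{\nu,k}$ has length $n_s+1$, and is obtained by appending $k$ to $s_a$ if $\nu\in a$, and $\om$ if $\nu\notin a$.
\end{itemize}

The following facts, for moves $e$ and words $w$, are immediate by induction on types.
\begin{itemize}
\item[(M1)] $s\sqsubseteq s\cdot e$.
\item[(M2)] $(s\cdot e)\rest J$ depends only on $s\rest J$ and $e$.
\item[(M3)] If $s$ and $s'$ have the same length and support, then so do $s\cdot w$ and $s'\cdot w$, and $w$ adds the same new entries to both.
\item[(M4)] Let $e\in M_\nu$, $t=s\cdot e$ and $n_s\le m<n_t$. Either $t_a(m)=\om$ for all $a\in u_s$, or there are $\nu'\le\nu$ and $k\in\om$ such that, for all $a\in u_s$, $t_a(m)$ is $k$ if $\nu'\in a$ and is $\om$ otherwise.
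\end{itemize}

\subsection{Large Sets of Moves}

We define a proper filter $\Fil_\nu$ on $M_\nu$ by recursion on $\nu$. Suppose $\Fil_{\nu'}$ is defined for all $\nu'<\nu$.

\begin{de}
A \emph{$\nu$-tree} is a non-empty set $Q$ of $\nu$-words, closed under initial segments, such that for each $w\in Q$ the set $\{e:we\in Q\}$ contains all free moves and includes a member of $\Fil_{\nu'}$ for every $\nu'<\nu$.

A \emph{$\nu$-target} is a set $O$ of $\nu$-words, closed under end-extension, such that for every $\nu$-word $v$ and every $\nu$-tree $Q$ there is $w\in Q$ with $vw\in O$.
\end{de}

The set of all $\nu$-words is both a $\nu$-tree and a $\nu$-target. The intersection of two $\nu$-trees is a $\nu$-tree. The intersection of two $\nu$-targets $O_1$ and $O_2$ is a $\nu$-target. Indeed, given $v$ and $Q$, take $w_1\in Q$ with $vw_1\in O_1$, and then take $w_2$ in the $\nu$-tree $\{w:w_1w\in Q\}$ with $vw_1w_2\in O_2$. Finally, taking $v$ empty, every $\nu$-tree meets every $\nu$-target.

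It follows that the sets
\[ [Q,O,K]=\{(\nu,w,k): w\in Q\cap O\text{ and }k>K(w)\}, \]
where $Q$ is a $\nu$-tree, $O$ is a $\nu$-target and $K:Q\cap O\to\om$, are non-empty and form a filter base. Let $\Fil_\nu$ be the filter on $M_\nu$ which they generate. This completes the recursion.

A set $L$ of moves is \emph{large} if it contains every free move, and $L\cap M_\nu\in\Fil_\nu$ for every $\nu$. The large sets form a filter. A set of moves is \emph{positive} if its complement is not large. Equivalently, it contains a free move, or for some $\nu$ it meets every member of $\Fil_\nu$.

\subsection{The Partial Order}

\begin{de}
Let $\PP$, ordered by inclusion, consist of all sets $p$ of positions such that:
\begin{itemize}
\item[(P1)] $p$ has a $\sqsubseteq$-least element, its \emph{stem};
\item[(P2)] for every $t\in p$, the set $\{e:t\cdot e\in p\}$ is large;
\item[(P3)] $p$ is $J$-determined for some countable $J\sub\Sm$.
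\end{itemize}
\end{de}

The set of all positions is the weakest condition. If $B$ satisfies (P2) and (P3), and $t\in B$, then
\[ B[t]=\{t'\in B:t\sqsubseteq t'\} \]
is a condition with stem $t$. Here (P2) follows from (M1), and for (P3) we add $u_t$ to $J$.

\begin{lemma}\label{L:ccc}
Two conditions are compatible if and only if they intersect. The forcing $\PP$ is ccc, and has size at most $2^{|\Lambda|}$.
\end{lemma}
\begin{proof}
Conditions are non-empty, and if $t\in p\cap q$ then $(p\cap q)[t]$ extends both $p$ and $q$.

Take uncountably many conditions. By the $\Delta$-system lemma two of them, $p$ and $q$, have stems of the same length which agree on their common support. The union of these two stems is obtained from either one by free moves. By (P2) it lies in $p\cap q$.

A condition is specified by a countable set $J\sub\Sm$ together with a subset of a countable set of positions. This gives the bound on the size.
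\end{proof}

Using free moves we see that, for each $a\in\Sm$ and $n\in\om$, the conditions whose stem $s$ has $a\in u_s$ and $n_s\ge n$ are dense. Stronger conditions have $\sqsubseteq$-larger stems. So, given a generic filter $G$, we can define $x_a\in(\om+1)^\om$ to be the union of the sequences $s_a$, as $s$ runs over the stems of members of $G$ with $a\in u_s$. We show that $(x_a)_{a\in\Sm}$ is a realization in $V[G]$.

\begin{lemma}\label{L:R2}
The family $(x_a)_{a\in\Sm}$ satisfies (R2).
\end{lemma}
\begin{proof}
Fix $\mu$. Every large set contains a move of type $\mu$, so by density $x_{\{\mu\}}$ has infinite domain. Let $h_\mu(m)$ be the least $m'>m$ with $x_{\{\mu\}}(m')<\om$.

Suppose some $\nu\in a\setminus b$ is not $\ge\mu$. Consider any condition $p$ whose stem $s$ has $a$, $b$ and $\{\mu\}$ in its support, and let $m=n_s$. Choose $e=(\nu,w,k)$ with $s\cdot e\in p$. Let $t$ be obtained from $s\cdot e$ by $k$ pauses. Then $t\in p$, $n_t>m+k$, $t_a(m)=k$ and $t_b(m)=\om$. Since $\mu\not\le\nu$, (M4) shows that $t_{\{\mu\}}$ has value $\om$ throughout $[m,n_t)$.

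So $p[t]$ forces that $(m,k)\in x_a\setminus x_b$ and $k<h_\mu(m)$. By density this happens for infinitely many $m$, and $x_a\setminus x_b>^*h_\mu$ fails.
\end{proof}

\subsection{Domination}

It remains to prove (R1). Fix a name $\dot h$ for an element of $\baire$. For each $m$ choose a maximal antichain $\An_m$ of conditions deciding $\dot h(m)$. By Lemma~\ref{L:ccc}, $\An_m$ is a countable family of pairwise disjoint sets of positions. Put $W_m=\bigcup\An_m$. For $t\in W_m$, let $v_m(t)$ be the value of $\dot h(m)$ forced by the unique member of $\An_m$ containing $t$. Fix a countable $J\sub\Sm$ such that every member of every $\An_m$ is $J$-determined.

\begin{lemma}\label{L:rank}
There is $\mu\in\Lambda$ such that, for every $\nu\ge\mu$:

(i) $\nu$ belongs to no member of $J$;

(ii) for every position $s$ and $m\in\om$, the set $O_\nu(s,m)$ of $\nu$-words $w$ which have an initial segment $w'$ with $s\cdot w'\in W_m$ is a $\nu$-target.
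\end{lemma}
\begin{proof}
Fix $m$ for the moment. Define an increasing sequence of sets of positions by $B_0=W_m$,
\[ B_{\alpha+1}=B_\alpha\cup\{s:\{e:s\cdot e\in B_\alpha\}\text{ is positive}\}, \]
and unions at limits. By (M2) each $B_\alpha$ is $J$-determined. The sequence is eventually constant, and the complement $C$ of its final value satisfies (P2) and (P3). If there were $s\in C$, then $C[s]$ would be a condition disjoint from $W_m$, and so incompatible with every member of $\An_m$. Hence $C$ is empty.

So each position $s$ has a rank $r_m(s)$, the least $\alpha$ with $s\in B_\alpha$. It is zero or a successor, and it depends only on $s\rest J$. For $s\notin W_m$ the set
\[ D(s,m)=\{e:r_m(s\cdot e)<r_m(s)\} \]
is positive, and by (M2) depends only on $s\rest J$ and $m$.

Thus, as $s$ and $m$ vary, only countably many sets $D=D(s,m)$ arise. For each one which contains no free move, choose a label $\nu_D$ such that $D$ meets every member of $\Fil_{\nu_D}$. For each $c\in J$ choose a label $\mu_c$ such that no element of $c$ is $\ge\mu_c$. Let $\mu$ be a strict upper bound of all these labels, and let $\nu\ge\mu$. Then (i) is clear.

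For (ii), $O_\nu(s,m)$ is certainly closed under end-extension. Given a $\nu$-word $v$ and a $\nu$-tree $Q$, choose $w\in Q$ for which $r_m(s\cdot vw)$ is least. Suppose this rank is not zero, and let $D=D(s\cdot vw,m)$. Either $D$ contains a free move, or it meets every member of $\Fil_{\nu_D}$, where $\nu_D<\nu$. In both cases there is $e\in D$ with $we\in Q$, contradicting the choice of $w$. So $s\cdot vw\in W_m$, and $vw\in O_\nu(s,m)$.
\end{proof}

Fix this $\mu$, which depends only on $\dot h$. We show that it serves as $\varphi(\dot h)$. So fix $a,b\in\Sm$ with $a\setminus b\ge\mu$. For positions $s$ and $t$ whose supports contain $a$ and $b$, write $s\trianglelefteq t$ if $s\sqsubseteq t$ and:
\begin{itemize}
\item[(A)] if $m<n_s$ and $s\in p\in\An_m$, then $t\in p$;
\item[(B)] if $n_s\le m<n_t$, $t_a(m)<\om$ and $t_a(m)\ne t_b(m)$, then $t\in W_m$ and $v_m(t)<t_a(m)$.
\end{itemize}
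This relation is reflexive. It is also transitive: if $t\trianglelefteq t'$, $m<n_t$ and $t\in W_m$, then (A) gives $t'\in W_m$ and $v_m(t')=v_m(t)$, so instances of (B) persist.

\begin{lemma}\label{L:large}
For every position $s$ with $a,b\in u_s$, the set $L(s)=\{e:s\trianglelefteq s\cdot e\}$ is large.
\end{lemma}
\begin{proof}
Let $L_0(s)$ be the set of moves $e$ such that (A) holds for $s$ and $s\cdot e$. Clause (A) involves at most $n_s$ conditions, so $L_0(s)$ is large by (P2). For free moves (B) is vacuous, so they all lie in $L(s)$. We prove that $L(s)\cap M_\nu\in\Fil_\nu$ by induction on $\nu$, for all $s$ at once.

\smallskip
\noindent\textbf{Case 1: $\nu\not\ge\mu$.} No label $\nu'\le\nu$ lies in $a\setminus b$. By (M4), clause (B) is vacuous for moves of type $\nu$. So $L(s)\cap M_\nu=L_0(s)\cap M_\nu$, which is in $\Fil_\nu$.

\smallskip
\noindent\textbf{Case 2: $\nu\ge\mu$.} Put $n=n_s$ and $s'=s\cdot\circ$. Let $Q$ be the set of $\nu$-words $e_0\cdots e_{l-1}$ such that $e_i\in L(s'\cdot e_0\cdots e_{i-1})$ for all $i<l$. By the inductive hypothesis $Q$ is a $\nu$-tree. If $w\in Q$ and $w'$ is an initial segment of $w$, then by transitivity
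\[ s\trianglelefteq s'\trianglelefteq s'\cdot w'\trianglelefteq s'\cdot w. \]
Let $O$ be the $\nu$-target $O_\nu(s',n)$ from Lemma~\ref{L:rank}. If $w\in Q\cap O$, then $s'\cdot w'\in W_n$ for some initial segment $w'$ of $w$. The length of $s'\cdot w'$ exceeds $n$, so (A) gives $s'\cdot w\in W_n$. Hence we can define $K(w)=v_n(s'\cdot w)$. We check that $[Q,O,K]\sub L(s)$.

Let $e=(\nu,w,k)\in[Q,O,K]$, and compare $t=s\cdot e=s^{\nu,k}\cdot w$ with $t'=s'\cdot w$. By (M3) they have the same length and support, and the only difference between them is that $t_c(n)=k$, whereas $t'_c(n)=\om$, for those $c\in u_s$ which contain $\nu$. By Lemma~\ref{L:rank}(i) no such $c$ is in $J$. So $t\rest J=t'\rest J$, and $t$ and $t'$ belong to the same members of each $\An_m$.

Since $s\trianglelefteq t'$, it follows that $s$ and $t$ satisfy (A), and satisfy (B) for all $m>n$. As for $m=n$, we have $t\in W_n$, and if $t_a(n)$ is finite then
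\[ t_a(n)=k>K(w)=v_n(t')=v_n(t). \]
Finally $s\sqsubseteq t$ by (M1). Thus $s\trianglelefteq t$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:forcing}]
By Lemmas~\ref{L:ccc} and~\ref{L:R2}, it suffices to show that, with $\dot h$, $\mu$, $a$ and $b$ as above, $\PP$ forces $x_a\setminus x_b>^*\dot h$.

Let $p$ be a condition. Strengthening it, we may assume that its stem $s$ has $a,b\in u_s$. Put
\[ q=\{t\in p:s\trianglelefteq t\}. \]
Then $q$ has least element $s$. It satisfies (P2), by Lemma~\ref{L:large}, transitivity of $\trianglelefteq$, and (P2) for $p$. If $p$ is $J'$-determined then $q$ is $(J\cup J'\cup u_s)$-determined. So $q$ is a condition extending $p$.

We claim that $q$ forces $x_a(m)>\dot h(m)$ for every $m\ge n_s$ in the domain of $x_a\setminus x_b$. If not, there are $m\ge n_s$ and a condition $r\sub q$, with stem $t$ of length greater than $m$, such that $t_a(m)<\om$, $t_a(m)\ne t_b(m)$, and $r$ forces $\dot h(m)\ge t_a(m)$. Since $s\trianglelefteq t$, clause (B) puts $t$ in a condition $p'\in\An_m$ which forces $\dot h(m)<t_a(m)$. But $t\in r\cap p'$, so $r$ and $p'$ are compatible. This contradiction proves the claim.

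So the conditions forcing $x_a\setminus x_b>^*\dot h$ are dense. Hence (R1) holds in $V[G]$, and $(x_a)_{a\in\Sm}$ is a realization.
\end{proof}

\section{Open Problems}

Theorem~\ref{T:forcing} applies to every label poset, but Lemma~\ref{L:inner} depends on the regularity of $\lambda$. So one case is missing from Corollary~\ref{C:values}.

\begin{ques}
Is it consistent that $\dd$ is singular and $\bx$ is not normal?
\end{ques}

In our models $\Delta$, paracompactness and normality fail together.

\begin{ques}
Can $\bx$ be paracompact while $\Delta$ fails? Can it be normal without being paracompact?
\end{ques}

Corollary~\ref{C:metric} says nothing about compact factors which have no non-trivial convergent sequences.

\begin{ques}
Is it consistent that no box product of infinitely many infinite compact spaces is normal?
\end{ques}

\begin{thebibliography}{99}

\bibitem{BBD} H. Barriga-Acosta, W. Brian and A. Dow, \emph{On Roitman's principles $\mathsf{MH}$ and $\Delta$}, arXiv:2309.10307.

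\bibitem{BG} H.A. Barriga-Acosta and P.M. Gartside, \emph{Monotone normality and nabla products}, Fund. Math. 254 (2021); arXiv:2006.15163.

\bibitem{BJ} T. Bartoszy\'nski and H. Judah, \emph{Set Theory: On the Structure of the Real Line}, A K Peters, 1995.

\bibitem{BD} J.E. Baumgartner and P. Dordal, \emph{Adjoining dominating functions}, J. Symbolic Logic 50 (1985), 94--101.

\bibitem{vD75} E.K. van Douwen, \emph{The box product of countably many metrizable spaces need not be normal}, Fund. Math. 88 (1975), 127--132.

\bibitem{vD80} E.K. van Douwen, \emph{Covering and separation properties of box products}, in: Surveys in General Topology, Academic Press, 1980, 55--129.

\bibitem{Gowers} W.T. Gowers, \emph{Lipschitz functions on classical spaces}, European J. Combin. 13 (1992), 141--151.

\bibitem{Groszek} M.J. Groszek, \emph{Combinatorics on ideals and forcing with trees}, J. Symbolic Logic 52 (1987), 582--593.

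\bibitem{Hechler} S.H. Hechler, \emph{On the existence of certain cofinal subsets of ${}^\om\om$}, in: Axiomatic Set Theory, Proc. Sympos. Pure Math. 13, Part II, Amer. Math. Soc., 1974, 155--173.

\bibitem{Kunen} K. Kunen, \emph{Paracompactness of box products of compact spaces}, Trans. Amer. Math. Soc. 240 (1978), 307--316.

\bibitem{Law88} L.B. Lawrence, \emph{The box product of countably many copies of the rationals is consistently paracompact}, Trans. Amer. Math. Soc. 309 (1988), 787--796.

\bibitem{Law96} L.B. Lawrence, \emph{Failure of normality in the box product of uncountably many real lines}, Trans. Amer. Math. Soc. 348 (1996), 187--203.

\bibitem{Roitman} J. Roitman, \emph{More paracompact box products}, Proc. Amer. Math. Soc. 74 (1979), 171--176.

\bibitem{RW} J. Roitman and S. Williams, \emph{Paracompactness, normality, and related properties of topologies on infinite products}, Topology Appl. 195 (2015), 79--92.

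\bibitem{Rudin} M.E. Rudin, \emph{The box product of countably many compact metric spaces}, General Topology Appl. 2 (1972), 293--298.

\end{thebibliography}

\end{document}
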